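\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newtheorem{rmk}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pv}{\mathrm{p.v.}}
\title{The maximal error in the local semicircle law at the spectral edge for Gaussian $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limiting distribution of the largest error in the local semicircle law at the edge of the Gaussian $\beta$-ensemble, for every $\beta>0$ and on every scale from just above $n^{-2/3}$ to the whole spectrum. If the semicircle law assigns $K\to\infty$ eigenvalues to a neighborhood of the edge, the largest error of the counting function there is $\frac1\pi\sqrt{2/\beta}\,(\log K-\frac34\log\log K)$ plus a term converging to a randomly shifted Gumbel variable. In particular we obtain the limit law of the Kolmogorov distance to the semicircle, which is the Fyodorov--Hiary--Keating prediction for the counting function. The proof compares the Gaussian and circular ensembles in the supremum norm.
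\end{abstract}

\section{Introduction and Summary}

We determine the error in the local semicircle law near the spectral edge of the Gaussian $\beta$-ensembles, down to its limiting distribution. The law itself was proved by Wong \cite{W} for $\beta\ge1$ at scales $n^{-2/3+\epsilon}$, following the work of Sinai and Soshnikov \cite{SS} on Wigner matrices.

\begin{defn}
For $\beta>0$, the Gaussian $\beta$-ensemble is the law on $\lambda_1>\dots>\lambda_n$ with density proportional to
\[
\prod_{j<k}|\lambda_j-\lambda_k|^\beta\exp\Big(-\beta n\sum_k\lambda_k^2\Big).
\]
\end{defn}

With $\rho(t)=\frac2\pi\sqrt{(1-t^2)_+}$, put
\[
F(\lambda)=n\int_\lambda^\infty\rho(t)\,dt,\qquad D_n(\lambda)=F(\lambda)-\#\{k:\lambda_k\ge\lambda\}.
\]
Thus $D_n/n$ is the empirical distribution function minus that of the semicircle law. Throughout,
\[
\gamma=\pi\sqrt{2\beta},\qquad a_K=\frac2\gamma\Big(\log K-\frac34\log\log K\Big).
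\]

The limit is described by a Gaussian field. For $0<\alpha\le1$ and $0<s<1/\alpha$, define $\vartheta_s\in(0,\pi)$ by $\vartheta_s-\sin\vartheta_s\cos\vartheta_s=\pi\alpha s$. Let $X=X_\alpha$ be the generalized Gaussian field on $(0,1/\alpha)$ with mean and covariance
\begin{equation}\label{eq:X}
\Big(\frac12-\frac1\beta\Big)\Big(\frac12-\frac{\vartheta_s}\pi\Big),\qquad
\frac1{\beta\pi^2}\log\left|\frac{\sin((\vartheta_s+\vartheta_t)/2)}{\sin((\vartheta_s-\vartheta_t)/2)}\right|.
\end{equation}
For $\alpha=0$ we take the limits of these expressions, $\frac14-\frac1{2\beta}$ and $\frac1{\beta\pi^2}\log\frac{s^{1/3}+t^{1/3}}{|s^{1/3}-t^{1/3}|}$, on $(0,\infty)$. Fix a smooth compactly supported mollifier and let $X^{(\epsilon)}$ be the mollification of $X$ at scale $\epsilon$. The critical multiplicative chaos of $X$ is the vague limit in probability
\begin{equation}\label{eq:Z}
Z^X(ds)=\lim_{\epsilon\to0}\epsilon\sqrt{\log(1/\epsilon)}\,e^{\gamma X^{(\epsilon)}(s)}\,ds.
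\end{equation}
Set $Z_\alpha^\pm=Z^{\pm X}((0,1))$. We shall see that these masses are almost surely positive and finite. Our main result is the following.

\begin{thm}\label{thm:main}
For every $\beta>0$ there is $c_\beta\in(0,\infty)$ with the following property. Let $0<r_n\le2$ satisfy $n^{2/3}r_n\to\infty$, put $K_n=F(1-r_n)$, and suppose that $K_n/n\to\alpha$. Let
\[
M_n^\pm=\pi\sqrt{2\beta}\sup_{\lambda\ge1-r_n}\big(\pm D_n(\lambda)\big)-2\log K_n+\frac32\log\log K_n.
\]
Then for all $x,y\in\R$,
\[
\PP(M_n^+\le x,\ M_n^-\le y)\longrightarrow\E\exp\big(-c_\beta(e^{-x}Z_\alpha^++e^{-y}Z_\alpha^-)\big).
\]
\end{thm}

\begin{rmk}
We have $K_n\asymp nr_n^{3/2}$. The convergence in probability proved in \cite{W} says that $\sup_{\lambda\ge1-r_n}|D_n|=o(K_n)$, for $\beta\ge1$ and $n^{-2/3+\epsilon}\le r_n\ll1$. Theorem \ref{thm:main} shows that this supremum is $a_{K_n}$ plus a tight variable; by passing to subsequences, this much needs no assumption on $K_n/n$. The range of scales is optimal, since an integer-valued function cannot approximate $F$ to within $o(K_n)$ if $K_n$ is bounded. All shrinking neighborhoods have $\alpha=0$ and share one limit law.
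\end{rmk}

\begin{cor}\label{cor:KS}
Let $d_n$ be the Kolmogorov distance between the empirical distribution and the semicircle law. Then, in distribution,
\[
\pi\sqrt{2\beta}\,n\,d_n-2\log n+\tfrac32\log\log n\longrightarrow \mathsf G+\log\big(c_\beta(Z_1^++Z_1^-)\big),
\]
where $\mathsf G$ is a standard Gumbel variable independent of $Z_1^\pm$.
\end{cor}

We shall work with the unfolded eigenvalues and their displacements,
\[
x_k=F(\lambda_k)+\tfrac12,\qquad u_k=x_k-k.
\]

\begin{thm}\label{thm:index}
There is $c_*=c_*(\beta)\in(0,\infty)$ such that, for integers $K\le n$ with $K\to\infty$ and $K/n\to\alpha$, and for all $t_\pm\in\R$,
\[
\PP\Big(\max_{k\le K}(\pm u_k)\le a_K+t_\pm\text{ for both signs}\Big)\longrightarrow\E\exp\Big(-c_*\sum_\pm e^{-\gamma t_\pm}Z_\alpha^\pm\Big).
\]
\end{thm}

\begin{cor}\label{cor:airy}
Let $\Lambda_1<\Lambda_2<\cdots$ be the eigenvalues of the stochastic Airy operator $-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}b'_x$. The conclusion of Theorem \ref{thm:index} holds as $K\to\infty$, with $\alpha=0$, for $u_k=\frac2{3\pi}(\Lambda_k)_+^{3/2}-k+\frac12$.
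\end{cor}

The extremes of the circular ensemble are understood, and we use those results as an input. The new step is Proposition \ref{prop:comp}. It says that two log-gases, conditioned on the same noisy values of a large but fixed number of block averages, can be compared particle by particle to within a small fraction of a spacing.

Section \ref{sec:ens} reviews earlier work and collects what we need about the two ensembles. Section \ref{sec:proof} proves the comparison and Theorem \ref{thm:index}. The appendix derives Theorem \ref{thm:main} and the corollaries, and proves the preparatory statements.

Constants may depend on $\beta$, and $\|\cdot\|_q$ is the $L^q$ norm of a random variable, $1\le q<\infty$. An event has \emph{overwhelming probability} in $N$ if its complement has probability $O_A(N^{-A})$ for every $A$.

\section{Gaussian and Circular Beta Ensembles}\label{sec:ens}

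Much has been learned about $D_n$ since \cite{W}. Bourgade, Erd\H os and Yau \cite{BEY} proved rigidity up to the edge with error $n^\epsilon$. Bourgade, Mody and Pain \cite{BMP} proved an optimal local law for the Stieltjes transform and reduced the error to $O(\log n)$. The leading constant of the maximal error was found by Claeys, Fahs, Lambert and Webb \cite{CFLW} for $\beta=2$, and by Bourgade, Lopatto and Zeitouni \cite{BLZ} in the bulk for all $\beta$. For the Airy process at $\beta=2$, Charlier and Claeys \cite{CC} proved an upper bound to leading order.

Convergence to a shifted Gumbel law belongs to the predictions of Fyodorov, Hiary and Keating \cite{FHK} and Fyodorov and Simm \cite{FS}. For the counting function of $\beta$-ensembles it is formulated in \cite[Section 1.3]{BMP}. Augeri and Zeitouni \cite{AZ} obtained the $\log\log n$ term in the companion problem for the modulus of the characteristic polynomial. For $D_n$ we know of no earlier proof of this term, or of tightness, for any $\beta$.

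More is known for the circular ensemble, whose density is proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$. Tightness is due to Chhaibi, Madaule and Najnudel \cite{CMN}, and convergence to Paquette and Zeitouni \cite{PZ}. The limit was identified in a recent preprint of Lambert, Najnudel, Paquette and Zeitouni \cite{LNPZ}.

To state these results, let $\varphi_n(\theta)=-2\Im\log\Phi_n^*(e^{i\theta})$, where $\Phi_n^*$ is the reversed orthogonal polynomial of the Killip--Nenciu model (see \cite[Section 1.1]{PZ}). This is a continuous stationary process on $\mathbb T=\R/2\pi\Z$. Write $\lfloor y\rfloor_\omega$ for the largest element of $\omega+2\pi\Z$ not exceeding $y$, and let
\[
C_n(\theta,\omega)=\lfloor(n+1)\theta+\varphi_n(\theta)\rfloor_\omega-(n+1)\theta.
\]
For an independent uniform angle $\omega$, the function $(C_n+\pi)/2\pi$ is the counting function of a circular ensemble of size $n+1$, minus its linear part, normalized to have average zero. Equivalently, $-(C_n+\pi)/2$ is the imaginary part of the logarithm of the characteristic polynomial.

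Let $Y_0$ be the centered Gaussian field on $\R/\Z$ with covariance $-\frac1{\beta\pi^2}\log|2\sin\pi(s-t)|$. For $Y_0$ the limit (\ref{eq:Z}) exists, has no atoms and charges every interval. Up to a constant factor it agrees with the other standard constructions of critical chaos \cite{DRSV,JS,P}.

\begin{thm}[{\cite[Sections 1.1--1.4]{PZ} for (i) and (ii); \cite{LNPZ} for (iii)}]\label{thm:PZ}
Let $b_n=2\pi a_n$. There is a finite random measure $\cD$ on $\mathbb T$ with the following properties.

(i) The variable $\max\varphi_n-b_n$ converges in law. So does $\sup_\theta C_n(\theta,\omega)$, for uniform $\omega$, after a deterministic centering. Each limit has a distribution function of the form $\E\exp(-ce^{-\gamma t/2\pi}\cD(\mathbb T))$ with $c\in(0,\infty)$.

(ii) For every $i\ge1$ there are an integer $k$ and a finite measure $p_i$ on $C[-2\pi k,0]$ such that the following holds for large $n$. Put $\theta_j=2\pi jk/n$ and $f_j(s)=\varphi_n(\theta_j+s/n)-b_n$, for $1\le j\le\lceil n/k\rceil$ and $-2\pi k\le s\le0$. The points $(\theta_j,f_j\vee(-i))$ with $|\max f_j|\le i$ can be coupled to a Poisson process of random intensity $\cD\otimes p_i$ so that, with probability at least $1-1/i$, the two are related by a bijection moving each coordinate by at most $1/i$.

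(iii) In the variable $s=\theta/2\pi$, the measure $\cD$ has the law of a positive constant multiple of $Z^{Y_0}$.
\end{thm}

Part (ii) is their Poisson approximation of the extremal landscape for the imaginary part, after taking truncated logarithms of the decorations.

We need a labelled version of the circular ensemble. Let $x_k=k+u_k$, $k\in\Z$, be increasing, with $u$ of period $n$ and average $\bar u$, and with density proportional to
\[
e^{-\bar u^2/2}\prod_{1\le j<k\le n}\sin^\beta\frac{\pi(x_k-x_j)}n .
\]
To obtain it, label the points $n\theta_j/2\pi$ so that $\bar u\in[0,1)$, and then rotate them so that $\bar u$ becomes an independent standard Gaussian. The unlabelled configuration has a uniformly bounded density with respect to the usual ensemble. From now on ``circular ensemble'' refers to this model, and $Y$ is $Y_0$ plus an independent standard Gaussian constant. The model is invariant under $u_k\mapsto-u_{-k}$, and $\max|u_k|-a_n$ is tight. The appendix deduces the following from Theorem \ref{thm:PZ}.

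\begin{prop}\label{prop:circ}
There is $c_*\in(0,\infty)$ such that, in the circular ensemble, for every closed arc $J$, intervals $B_1,\dots,B_Q$, bounded continuous $\Phi$, real $t$ and either sign,
\begin{multline*}
\E\Big[\Phi\Big(\Big(\frac1n\sum_{k\in nB_i}u_k\Big)_i\Big);\ \max_{k\in nJ}(\pm u_k)\le a_n+t\Big]\\
\longrightarrow\E\Big[\Phi\Big(\Big(\int_{B_i}Y\Big)_i\Big)\exp\big(-c_*e^{-\gamma t}Z^{\pm Y}(J)\big)\Big].
\end{multline*}
\end{prop}

\begin{defn}
A window is a set of $N$ consecutive labels. In the Gaussian ensemble its depth $L$ is the smaller of the numbers of labels on its two sides. In the circular ensemble $L=n$. We always require $4N\le L\le N^2$. The neighborhood of the window consists of the labels within distance $L/4$ of it.
\end{defn}

Write $\nu=\sum\delta_{\lambda_k}-n\rho\,dt$ in the Gaussian case, and $\nu=\sum_{k=1}^n\delta_{x_k/n}-n\,ds$ on $\R/\Z$ in the circular case. In both cases let $\Delta(x)=x-k-\frac12$ for $x_k\le x<x_{k+1}$. In the Gaussian case $\Delta$ is $D_n$ in the variable $x=F(\lambda)+\frac12$; we write $\lambda(x)$ for the inverse map and $\hat k=\min(k,n+1-k)$. The next two lemmas follow by the methods of \cite{BMP} and \cite{J}. Their proofs are in the appendix.

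\begin{lem}\label{lem:rig}
(a) In the Gaussian ensemble, if $0<\kappa\le1$ and $|f^{(m)}(t)|\le\kappa(\kappa+|t-1|)^{-m-1}$ on $\R$ for $m=1,2$, then $\|\nu(f)\|_q\le C_q$. In the circular ensemble, $\|\nu(f)\|_q\le C_q\sup|f''|$.

(b) In the Gaussian ensemble, $\|u_k\|_q\le C_q\log(1+\hat k)$. In either ensemble, every interval $B$ of labels in the neighborhood of a window satisfies
\[
\Big\|\sum_{k\in B}u_k\Big\|_q\le C_q|B|\log^2(2L/|B|).
\]
\end{lem}

\begin{lem}\label{lem:clt}
In the Gaussian ensemble let $K\to\infty$ and $K/n\to\alpha$. For compact intervals $B\subset(0,1/\alpha)$ and test functions $b\in C_c^\infty(0,1/\alpha)$, the variables $K^{-1}\sum_{k\in KB}u_k$ and $\int b(s)\Delta(Ks)\,ds$ converge jointly in law to $\int_BX$ and $\int bX$. The same holds in the circular ensemble, on $\R/\Z$, with $K=n$ and $Y$ in place of $X$.
\end{lem}

\begin{lem}\label{lem:equiv}
Let $J$ be an open interval with $|J|<1/4$ and $\bar J\subset(0,1/\alpha)$. The restrictions of $X$ and $Y$ to $J$ have equivalent laws.
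\end{lem}

\begin{proof}
Up to a constant, the covariance of $X$ is $\sum_k k^{-1}\sin k\vartheta_s\sin k\vartheta_t$ if $\alpha>0$, and $\int_0^\infty\xi^{-1}\sin(\xi s^{1/3})\sin(\xi t^{1/3})\,d\xi$ if $\alpha=0$. That of $Y$ is $1+\frac1{\beta\pi^2}\sum_k k^{-1}\cos2\pi k(s-t)$. Sobolev spaces are locally invariant under diffeomorphisms, so on $C_c^\infty(J)$ both covariance forms are equivalent to the squared $H^{-1/2}$ norm. Their difference has a kernel that is smooth on $\bar J^2$, and is therefore Hilbert--Schmidt for this norm. The means are smooth as well. The Feldman--H\'ajek theorem applies.
\end{proof}

It follows that $Z^{\pm X}$ exist, have no atoms and charge every interval. On $J$ they are given by the same measurable functions of the field as $Z^{\pm Y}$.

\section{Monotonicity considerations}\label{sec:proof}

We first prove a comparison principle for particles with convex pair interactions, and then show that it applies to windows of either ensemble. We use it once to obtain a tail bound, and once more to transfer the limit law.

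The first lemma is a quantitative form of Holley's coupling argument \cite{H}. Driving two log-gases by the same noise, so that their difference obeys a maximum principle, is familiar from \cite{BEYY}.

\begin{lem}\label{lem:holley}
Consider finitely many particles, of which those with labels in $I$ are free and the others are frozen. Let $m>0$ and
\[
\mathcal E(x)=\sum_{j<k}V_{jk}(x_k-x_j)+\frac m2\sum_{k\in I}x_k^2,
\]
where the first sum runs over pairs containing a free particle and each $V_{jk}:\R\to(-\infty,\infty]$ is convex and lower semicontinuous. Let the free coordinates of $x$ and $z$ have compactly supported densities proportional to $e^{-\mathcal E-W}$ and $e^{-\mathcal E-\tilde W}$, with $W,\tilde W$ smooth near the supports. Suppose $x_j\le z_j$ for all frozen $j$. Then there is a coupling with
\[
m\Big\|\max_{k\in I}(x_k-z_k)_+\Big\|_q\le\Big\|\max_{k\in I}\big(\partial_k\tilde W(z)-\partial_kW(x)\big)_+\Big\|_q .
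\]
\end{lem}

Convex one-particle potentials and hard walls are allowed here, since they are interactions with extra frozen particles.

\begin{proof}
We may take $W,\tilde W$ smooth with compact support. Suppose first that each $V_{jk}'$ is Lipschitz on $\R$. Run the Langevin diffusion $dx_k=-\partial_k(\mathcal E+W)\,dt+\sqrt2\,dB_k$, $k\in I$, and the corresponding one for $z$, with the same Brownian motions. Start both in equilibrium. A limit point of the time averages of the joint law is a stationary coupling, and we work under it.

Let $M$ and $e$ be the maxima on the left and on the right. The differences $x_k-z_k$ are $C^1$ in time. If $x_k-z_k=M>0$, then $x_k-x_j\ge z_k-z_j$ for every $j$, free or frozen. By convexity, each pair force on $x_k$ is at most the corresponding force on $z_k$. Hence $M'\le-mM+e$ almost everywhere, and
\[
M_t\le \exp(-mt)M_0+\int_0^t\exp(-m(t-s))\,e_s\,ds .
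\]
The marginals have Gaussian tails. Minkowski's inequality and stationarity give $m\|M\|_q\le\|e\|_q$.

In general, replace $V_{jk}(s)$ by $\inf_{s'}\{V_{jk}(s')+(s-s')^2/\delta\}$. These functions are convex, have Lipschitz derivatives, and increase to $V_{jk}$ as $\delta\downarrow0$. The marginals converge by dominated convergence. The inequality passes to a weak limit of the couplings, because $e$ is bounded and continuous while $M$ is nonnegative and continuous.
\end{proof}

As in \cite{BEY}, we study a window by freezing the particles around it. Shift labels and positions so that the window is $\{1,\dots,N\}$, with $N$ large, and put
\[
R=N^{1/100},\qquad d_k=\min(k,N+1-k),\qquad I=\{k:d_k>\sqrt N\}.
\]
Our reference energy is that of a window surrounded by a perfect lattice:
\[
H(x)=-\beta\sum_{1\le j<k\le N}\log(x_k-x_j)+\sum_{k\in I}U(x_k),
\]
where $U'=-\beta\Omega$ and $\Omega(s)=\pv\sum_{j\in\Z\setminus[1,N]}(s-j)^{-1}$. We set $H=\infty$ on unordered configurations. Then $-\partial_kH=\beta f_k$, where
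\[
f_k(x)=\sum_{1\le j\le N,\ j\ne k}\frac1{x_k-x_j}+\Omega(x_k).
\]

\begin{defn}
A local gas is a law on $x_k=k+u_k$, $1\le k\le N$, with all $|u_k|\le R$, of the following form. The coordinates outside $I$ are frozen. Those in $I$ have density proportional to $e^{-H-W}$ on the box $\{|u_k|\le R\}$, with $W$ smooth near the box. Its defect is the random variable
\[
\Xi=\max_{k\in I}\ N(d_k/N)^{9/8}\,|\partial_kW(x)|.
\]
\end{defn}

For a window in either ensemble, let $\cF$ be generated by all particles with labels outside $I$. Let $\cG$ be the event that $|u_k|\le R$ throughout the neighborhood of the window. By Lemma \ref{lem:rig}(b), $\cG$ has overwhelming probability in $N$.

\begin{lem}\label{lem:defect}
Conditionally on $\cG$ and $\cF$, the window is a local gas. Its defect satisfies $\|\Xi 1_\cG\|_q\le C_q\log^2(2L/N)$.
\end{lem}

\begin{proof}
The function $W$ is smooth, because the divided differences of $\lambda(\cdot)$, or of the sine, are smooth and nonzero, and the particles outside the window stay away from the free ones. Let $p$ be the conditional density. Fix $k\in I$ and write $x=x_k$, $d=d_k$. We must estimate $\partial_k\log p-\beta f_k$.

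Consider the Gaussian case. By symmetry assume that the nearer edge is $1$, and let $\kappa=(L/n)^{2/3}$. On the neighborhood, $|\lambda'|\asymp\kappa/L$ and $|\lambda^{(m)}|\le C_m\kappa/L^m$. Since $\pv\int\rho(t)(\lambda-t)^{-1}dt=2\lambda$ on $(-1,1)$,
\[
\partial_k\log p=\frac{\lambda''(x)}{\lambda'(x)}+\beta\sum_{j\ne k}\frac{\lambda'(x)}{\lambda(x)-\lambda_j}-\beta\,\pv\!\int\frac{\lambda'(x)\,n\rho(t)}{\lambda(x)-t}\,dt .
\]
Take a cutoff $\chi$, smooth at scale $L$, equal to $1$ within $L/16$ of the window and supported within $L/8$ of it. Write
\[
\frac{\lambda'(x)}{\lambda(x)-t}=\frac{\chi(s)}{x-s}+r_x(t),\qquad s=F(t)+\tfrac12,
\]
with $s$ shifted like the labels. The poles cancel, and both $Lr_x$ and $L^2\partial_xr_x$ satisfy the hypothesis of Lemma \ref{lem:rig}(a) up to a constant. Integrating in $x$ gives $\|\sup_{1\le x\le N}|\nu(r_x)|\|_q\le C_q/L$. The terms $r_x(\lambda(x))$ and $\lambda''/\lambda'$ are $O(1/L)$. Therefore
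\begin{equation}\label{eq:score}
\frac1\beta\partial_k\log p=\sum_{j\ne k}\frac{\chi(x_j)}{x-x_j}-\pv\!\int\frac{\chi(s)}{x-s}\,ds+O(\xi/L),
\end{equation}
where $\xi\ge1$ does not depend on $k$ and $\|\xi\|_q\le C_q$. In the circular case the kernel is $\frac\pi n\cot\frac{\pi(x-s)}n$, whose principal value integral vanishes, and there is an extra term $-\bar u/n$. The same decomposition gives (\ref{eq:score}).

Subtract $f_k$. The principal value sum and integral of $(1-\chi(s))/(x-s)$ differ by $O(1/L)$. Apart from $O(\xi/L)$, what remains is
\[
\sum_{j\notin[1,N]}\Big(\frac{\chi(j+u_j)}{x-j-u_j}-\frac{\chi(j)}{x-j}\Big).
\]
Consider $j\le0$, the other side being the same, and let $S_i=\sum_{-i<j\le0}u_j$. On $\cG$, Taylor's formula and summation by parts bound this part by a constant times
\[
\frac{R^2}{d^2}+\sum_{i\le L/4}\frac{|S_i|}{(d+i)^3}
\le\frac1d+d^{-9/8}\sum_{i\le N}\frac{|S_i|}{i^{15/8}}+\sum_{N<i\le L/4}\frac{|S_i|}{i^3}.
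\]
The last two sums do not depend on $k$. By Lemma \ref{lem:rig}(b), their norms are at most $C_qN^{1/8}\log^2(2L/N)$ and $C_qN^{-1}\log^2(2L/N)$. Multiplying by $N^{-1/8}d^{9/8}$ finishes the proof.
\end{proof}

The lattice supplies a mass $m\asymp1/N$ in Lemma \ref{lem:holley}, and the defect is a force of the same order. This gives a comparison with error of order one. To make the error small we increase the mass by conditioning on a noisy observation, an idea borrowed from stochastic localization \cite{E}.

Divide $I$ into $Q$ consecutive blocks $B$ whose lengths differ by at most one. Let $\bar u_B$ be the average of $u$ over $B$, and observe
\begin{equation}\label{eq:obs}
g_B=\bar u_B+\frac2{\sqrt\beta}\,\zeta_B,
\end{equation}
with independent standard Gaussians $\zeta_B$. Conditioning on $g$ multiplies the density by $\exp(-\frac\beta8\sum_B(\bar u_B-g_B)^2)$. We allow $Q=0$, which means no observation. The noise level is chosen so that the pair interactions stay convex.

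\begin{prop}\label{prop:comp}
Fix $Q\ge0$ and $\delta>0$, and let $N\ge N_0(Q,\delta)$. Let $\PP$ and $\PP'$ be two local gases conditioned on the same value of $g$, with all $|g_B|\le R$. They have a coupling $(u,u')$ such that
\[
\E\max_{d_k\ge\delta N}(u_k-u_k')_+^3\le\mathcal R:=C_\delta(1+Q)^{-3/10}\big(1+\E\,\Xi^{30}+\E'\,\Xi^{30}\big).
\]
Consequently, for $S\subset\{k:d_k\ge\delta N\}$, $t\in\R$, $\tau>0$ and either sign,
\begin{equation}\label{eq:comp}
\PP\big(\max_S(\pm u_k)>t+\tau\big)\le\PP'\big(\max_S(\pm u_k)>t\big)+\tau^{-3}\mathcal R.
\end{equation}
\end{prop}

\begin{proof}
We first put $\mathcal E=H+\frac\beta8\sum_B(\bar u_B-g_B)^2$ in the form required by Lemma \ref{lem:holley}. Use
\[
\bar u_B^2=\frac1{|B|}\sum_{k\in B}u_k^2-\frac1{|B|^2}\sum_{j<k\text{ in }B}(u_k-u_j)^2 .
\]
For a pair in one block, the interaction at distance $s$ has second derivative $\beta/s^2-\beta/(4|B|^2)$. This is nonnegative for $s\le2|B|$. Larger distances will not occur, and we declare the interaction infinite there. Also $U''\ge\beta/N$ on $(0,N+1)$, and $|B|\le N/Q$. So we may take
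\[
m=\frac{\beta(1+Q)}{4N}.
\]

Let $x$ and $y$ have laws $\PP$ and $\PP'$, with perturbations $W,W'$ and defects $\Xi,\Xi'$. Their frozen particles need not be ordered relative to each other, so we push $y$ to the right. With $\epsilon=(1+Q)^{-1/10}$, set
\[
h(s)=\epsilon\Big(\frac N{s+\sqrt N}\Big)^{1/4}+\epsilon\Big(\frac N{N+1-s+\sqrt N}\Big)^{1/4},\qquad\phi(s)=s+h(s),
\]
and $z_k=\phi(y_k)$ for $1\le k\le N$. On $[1-R,N+R]$ we have $\epsilon\le h\le CN^{1/8}$ and $|h'|\le CN^{-3/8}$, so $\phi$ is increasing. For frozen $j$ we have $h(y_j)\ge c\epsilon N^{1/8}\ge2R$, and hence $z_j\ge x_j$. The walls of the box also move to the right. On the new box, $z$ has density proportional to $e^{-\mathcal E-\tilde W}$ with $\tilde W$ smooth. For $k\in B$, the change of variables gives
\begin{align}\label{eq:Wt}
-\partial_k\tilde W(z)={}&\beta\Big(\frac{f_k(y)}{\phi'}-f_k(z)\Big)+\frac\beta{4|B|}\Big(\bar u_B(z)-g_B-\frac{\bar u_B(y)-g_B}{\phi'}\Big)\nonumber\\
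&-\frac{\partial_kW'(y)}{\phi'}-\frac{\phi''}{\phi'^2},
\end{align}
where the derivatives of $\phi$ are taken at $y_k$. The second term is absent if $Q=0$. Otherwise its bracket is at least $\epsilon-CRN^{-3/8}$, so the term is at least $c\epsilon Q/N$.

Put $v=y_k$ and $\theta=N^{1/4}d_k^{-5/4}$, so that $1/d_k\le\theta\le N^{-3/8}$. The last term of (\ref{eq:Wt}) is $o(\theta)$. Here and below, $o(\cdot)$ is uniform in $k$ and in the configuration. We claim that
\begin{equation}\label{eq:barrier}
\frac{f_k(y)}{\phi'(v)}-f_k(z)=\pv\!\int_\R\frac{h(v)-h(s)1_{[1/2,N+1/2]}(s)}{(v-s)^2}\,ds+o(\theta).
\end{equation}
The particle $j$ contributes $(1+O(N^{-3/8}))\,w(y_j)$ to the left side, where
\[
w(s)=\frac{h(v)-h(s)-h'(v)(v-s)}{(v-s)^2}=-\int_0^1(1-r)\,h''(v+r(s-v))\,dr.
\]
In particular, small gaps cause no singularity. The function $h''$ is positive and changes by a factor $1+O(R/\sqrt N)$ over distances $O(R)$, so the same holds for $-w$. Splitting at $|s-v|=d_k/2$ shows that $\int_{1/2}^{N+1/2}|w|\le C\theta\log N$. The missing term $j=k$ is $O(\theta/d_k)$. Hence the particles contribute $\int_{1/2}^{N+1/2}w+o(\theta)$ in total.

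By the midpoint rule, $\Omega=\Omega_0+O(d_k^{-2})$ at $v$ and at $\phi(v)$, where $\Omega_0(s)=\log\frac{N+1/2-s}{s-1/2}$. So the lattice contributes
\[
-h'(v)\Omega_0(v)-h(v)\Omega_0'(v)+o(\theta).
\]
Now $\Omega_0(v)=-\pv\int_{1/2}^{N+1/2}(v-s)^{-1}ds$, and $-\Omega_0'(v)$ is the integral of $(v-s)^{-2}$ over the complement of this interval. Adding the two contributions proves (\ref{eq:barrier}).

Differentiating $\pv\int_0^\infty s^{-1/4}(v-s)^{-1}ds=-\pi v^{-1/4}$ gives
\[
\pv\!\int_\R\frac{v^{-1/4}-s^{-1/4}1_{s>0}}{(v-s)^2}\,ds=\frac\pi4v^{-5/4}.
\]
Apply this to each of the two terms of $h$. Cutting them off outside $[1/2,N+1/2]$ only increases the integral. So (\ref{eq:barrier}) is at least $c\epsilon\theta$ for large $N$.

With $T=(N/d_k)^{5/4}+Q$, we have shown that
\[
N\big(\partial_k\tilde W(z)-\partial_kW(x)\big)\le2(\Xi+\Xi')T^{9/10}-c\epsilon T\le C\epsilon^{-9}(\Xi+\Xi')^{10}.
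\]
Since $Nm\asymp\epsilon^{-10}$, Lemma \ref{lem:holley} gives a coupling with
\[
\big\|\max_I(x_k-z_k)_+\big\|_3\le C\epsilon\,\|(\Xi+\Xi')^{10}\|_3 .
\]
Finally $z_k-y_k\le C_\delta\epsilon$ when $d_k\ge\delta N$. This proves the first assertion. Markov's inequality gives (\ref{eq:comp}); for the minus sign, use the coupling with the two gases interchanged.
\end{proof}

Our first application controls all scales near the edge at once. Of the results on the extremes of the circular ensemble it uses only tightness.

\begin{prop}\label{prop:tail}
In the Gaussian ensemble, for all $n$, $K\ge3$ and $t\ge1$,
\[
\PP\big(\max_{\hat k\le K}|u_k|>a_K+t\big)\le C/t .
\]
\end{prop}

\begin{proof}
Take a window with $N$ large and $L\le20N$. Fix a sign, and let $M$ be the maximum of $\pm u_k$ over $d_k\ge N/4$. We claim that
\begin{equation}\label{eq:tail}
\PP(M>a_N+t)\le Ct^{-2}.
\end{equation}
For $t\ge R$ this follows from Lemma \ref{lem:rig}(b) and a union bound. So assume $t_0\le t\le R$, with $t_0$ a large constant.

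Let $T=\lceil t^2\rceil$, and cut a circular ensemble of size $TN$ into $T$ windows. Let $M_i$ and $\cF_i$ be the corresponding maxima and $\sigma$-fields. Put $A_i=\{M_i>a_N+t/2\}$ and $E_i=\bigcap_{j\ne i}A_j^c\in\cF_i$. Since $a_{TN}\le a_N+C\log T$, tightness gives $\PP(E_i)\ge1/2$ if $t_0$ is large.

Apply (\ref{eq:comp}), with $Q=0$ and $\tau=t/2$, to the conditional laws of the Gaussian window and of the $i$-th circular window. Integrate over the Gaussian exterior, and over the circular exterior restricted to $E_i$. Removing the conditioning on the events $\cG$ costs $O(N^{-1})$. By Lemma \ref{lem:defect},
\[
\PP(A_i\cap E_i)\ge\tfrac12\PP(M>a_N+t)-Ct^{-3}\log^{60}T-CN^{-1}.
\]
The events $A_i\cap E_i$ are disjoint, so one of them has probability at most $1/T$. This proves (\ref{eq:tail}).

Each large dyadic range of $\hat k$ is covered by the middle halves of a bounded number of such windows. Moreover $a_K-a_N\ge c\log(K/N)$ for $3\le N\le K$. Summing (\ref{eq:tail}) gives $\sum_{i\ge0}C(t+ci)^{-2}\le C/t$. Lemma \ref{lem:rig}(b) handles the boundedly many remaining labels.
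\end{proof}

Now let $K$ and $\alpha$ be as in Theorem \ref{thm:index}. Take an open interval $J\subset(0,1/\alpha)$ with $|J|<1/4$, at distance more than $4|J|$ from the endpoints, and a closed interval $J'\subset J$. The labels in $KJ$ form a window with $L/N$ bounded. Define
\[
A^\pm=\Big\{\max_{k\in KJ'}(\pm u_k)\le a_K+t_\pm\Big\},\qquad
\Psi^\pm(X)=\exp\big(-c_*e^{-\gamma t_\pm}Z^{\pm X}(J')\big).
\]
Let $g$ be the observation (\ref{eq:obs}) in this window. Define $g^X$ and $g^Y$ in the same way from the averages of $X$ and $Y$ over $Q$ equal subintervals of $J$. Put
\[
\Psi_Q^\pm(g)=\E\big[\Psi^\pm(Y)\mid g^Y=g\big].
\]
By Bayes' formula this is a continuous function of $g$. It is also $\gamma$-Lipschitz in $t_\pm$.

\begin{prop}\label{prop:window}
As $Q\to\infty$, $\Psi_Q^\pm(g^X)\to\Psi^\pm(X)$ in probability. In the Gaussian ensemble,
\[
\PP(A^\pm\mid\cF,g)=\Psi_Q^\pm(g)+o(1),\qquad
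\PP(A^+\cap A^-\mid\cF,g)\le\Psi_Q^+(g)\Psi_Q^-(g)+o(1),
\]
where the errors tend to zero in $L^1$ as $n\to\infty$ and then $Q\to\infty$.
\end{prop}

\begin{proof}
For $b\in C_c^\infty(J)$ we have $\sum_B(\int_Bb)\,g_B^Y\to\int bY$ in $L^2$, the noise contributing variance $O(1/Q)$. So every bounded measurable function of $Y|_J$ is an $L^2$ limit of functions of $g^Y$. In particular $\Psi_Q^\pm(g^Y)\to\Psi^\pm(Y)$ in probability, and Lemma \ref{lem:equiv} transfers this to $X$.

For the second assertion we compare with the window $KJ$ in a circular ensemble of size $K$, whose law we call $\PP'$. We may condition both ensembles on their events $\cG$, at a cost $o(1)$. Fix $Q$. By Lemmas \ref{lem:rig}(b) and \ref{lem:clt}, the block averages converge in law. Because of the Gaussian noise, the laws of $g$ under $\PP$ and $\PP'$ then converge in total variation to those of $g^X$ and $g^Y$. By Proposition \ref{prop:circ} and Bayes' formula,
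\begin{equation}\label{eq:bayes}
\PP'(A^\pm\mid g)\to\Psi_Q^\pm(g)\quad\text{locally uniformly in }g.
\end{equation}

We must control the circular defect at values of $g$ drawn from the Gaussian ensemble. The laws of $g^X$ and $g^Y$ are the images of those of $X|_J$ and $Y|_J$ under one Markov kernel. By Lemma \ref{lem:equiv}, for each $\eta>0$ there is therefore $C_\eta$, \emph{independent of $Q$}, such that
\[
\PP(g^X\in S)\le C_\eta\PP(g^Y\in S)+\eta\qquad\text{for all Borel sets }S.
\]
Combine this with Lemma \ref{lem:defect} and Markov's inequality. There is $C'_\eta$, independent of $Q$, such that with $\PP$-probability at least $1-3\eta-o(1)$,
\[
\E[\Xi^{30}\mid\cF,g]\le C'_\eta,\qquad\E'[\Xi^{30}\mid g]\le C'_\eta,\qquad\max_B|g_B|\le R.
\]
On this event apply (\ref{eq:comp}) in both directions with $\tau=Q^{-1/20}$, and average over the circular exterior given $g$. Use (\ref{eq:bayes}) at the levels $t_\pm+\tau$ and $t_\pm-\tau$. This gives
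\[
\limsup_{n\to\infty}\E\big|\PP(A^\pm\mid\cF,g)-\Psi_Q^\pm(g)\big|\le3\eta+\gamma Q^{-1/20}+C''_\eta Q^{-3/20}.
\]
Let $Q\to\infty$ and then $\eta\to0$.

Finally, given $\cF$ and $g$, the density is a product of one- and two-particle factors on the ordered part of a box. The logarithm of the factor for $j,k$ has mixed derivative
\[
\frac{\beta\lambda'(x_j)\lambda'(x_k)}{(\lambda(x_j)-\lambda(x_k))^2}-\frac\beta{4|B|^2}1_{\{j,k\text{ lie in one block }B\}}.
\]
For large $Q$ and $n$ this is positive, since $\lambda'$ varies by a factor $1+O(1/Q)$ over a block. So the density is log-supermodular, and the FKG inequality holds \cite{KR}. The event $A^+$ is decreasing and $A^-$ is increasing, so they are negatively correlated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Let $\Sigma\subset(0,1/\alpha)$ be a compact interval. We first show that
\begin{equation}\label{eq:compact}
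\PP\Big(\max_{k\in K\Sigma}(\pm u_k)\le a_K+t_\pm\text{ for both signs}\Big)\to\E\exp\Big(-c_*\sum_\pm e^{-\gamma t_\pm}Z^{\pm X}(\Sigma)\Big).
\end{equation}
Cut $\Sigma$ at finitely many points into short open intervals $J_i$, and choose closed intervals $J_i'\subset J_i$. Give each window its own independent observation noise. The events and block averages of the other windows are measurable with respect to the $\sigma$-field $\cF$ of the $i$-th. We can therefore apply Proposition \ref{prop:window} to one window after another, using $1_{A^+\cap A^-}\ge1_{A^+}+1_{A^-}-1$ for the lower bound. Let $n\to\infty$, using Lemma \ref{lem:clt}, and then $Q\to\infty$. All limit points of $\PP(\bigcap_iA_i^+\cap A_i^-)$ lie between
\[
\E\prod_i\big(\Psi_i^+(X)+\Psi_i^-(X)-1\big)_+\qquad\text{and}\qquad\E\prod_i\Psi_i^+(X)\Psi_i^-(X).
\]

The omitted part of $\Sigma$ is covered by small intervals around the endpoints of the $J_i$. Apply Proposition \ref{prop:window} to each of these separately. As $Z^{\pm X}$ have no atoms, the limiting probability of an exceedance there tends to zero when $J_i'\uparrow J_i$. So the two bounds, with $J_i'$ replaced by $J_i$, hold for the left side of (\ref{eq:compact}). The two products lie in $[0,1]$ and differ by at most
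\[
\sum_i(1-\Psi_i^+)(1-\Psi_i^-)\le C\,Z^{-X}(\Sigma)\max_iZ^X(J_i).
\]
This tends to zero almost surely with the mesh, which proves (\ref{eq:compact}).

Take $\Sigma=[\epsilon,1]$ if $\alpha<1$, and $\Sigma=[\epsilon,1-\epsilon]$ if $\alpha=1$. For large $n$, the labels $k\le K$ outside $K\Sigma$ have $\hat k\le2\epsilon K$. By Proposition \ref{prop:tail}, they change the probability by $O(1/\log(1/\epsilon))$. Letting $\epsilon\to0$ proves the stated convergence. Proposition \ref{prop:tail} and (\ref{eq:compact}) also give $\E\exp(-c_*e^{-\gamma t}(Z_\alpha^++Z_\alpha^-))\ge1-C/t$, so both masses are almost surely finite.
\end{proof}

\section{Conclusion}

We have found the joint limit law of the largest excess and the largest deficit of eigenvalues, for every $\beta>0$ and every scale at which the semicircle law holds at the edge. The comparison behind it uses only the convexity of the logarithmic interaction and moment bounds on linear statistics. The proof of (\ref{eq:compact}) applies equally to the circular ensemble, with $Y$ in place of $X$. There it gives the joint convergence of the maximum and the minimum, a question left open in \cite[Section 1.4]{PZ}.

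The constant $c_\beta$ is inherited from \cite{PZ} and is not explicit. We have not treated the modulus of the characteristic polynomial, which is not a monotone function of the eigenvalues.

\section{Appendix}

\begin{proof}[Proof of Theorem \ref{thm:main} and the corollaries]
The function $D_n$ is nonincreasing between eigenvalues, vanishes at infinity, and has one-sided limits $u_k\pm\frac12$ at $\lambda_k$. If $k_*$ eigenvalues exceed $1-r_n$, then
\[
\max_{k\le k_*}(\pm u_k)+\tfrac12\le\sup_{\lambda\ge1-r_n}(\pm D_n)\le\Big(\max_{k\le(k_*+1)\wedge n}(\pm u_k)+\tfrac12\Big)_+ .
\]
By Lemma \ref{lem:rig}(b), $k_*-K_n=o(\sqrt{K_n})$ in probability. Apply Theorem \ref{thm:index} with $K=\lfloor K_n\pm\sqrt{K_n}\rfloor\wedge n$. Both choices give the same limit and have $a_K-a_{K_n}\to0$. This proves Theorem \ref{thm:main} with $c_\beta=c_*e^{\gamma/2}$.

Corollary \ref{cor:KS} is the case $r_n=2$, $x=y$, since $0\le D_n(\lambda)\le D_n(-1)$ for $\lambda<-1$. For Corollary \ref{cor:airy}, the vector $(2n^{2/3}(1-\lambda_k))_{k\le K}$ converges in law to $(\Lambda_k)_{k\le K}$ for each fixed $K$ \cite{RRV}. Hence so do the corresponding $u_k$. Apply Theorem \ref{thm:index} with $n=n(K)$ growing sufficiently fast.
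\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rig}]
We begin with the local law. In the Gaussian case it is due to \cite{BMP}; we give a short version of their argument that covers both ensembles. Let $z=E+i\eta$ with $0<\eta\le2\pi$.

In the Gaussian case take $|E|\le1$ and $\psi(t)=(z-t)^{-1}$, and put
\[
S=\sum_j\psi(\lambda_j),\qquad G=S-2n(z-\sqrt{z^2-1}),\qquad P=G-4n\sqrt{z^2-1}.
\]
In the circular case it suffices to treat the usual ensemble. Take $\psi(\theta)=\frac12\cot\frac{z-\theta}2$, $S=\sum_j\psi(\theta_j)$, $G=S+in/2$ and $P=S-in/2$. In both cases $G=\nu(\psi)$. Write $\psi_j,\psi_j'$ for the values at the $j$-th particle. Integration by parts gives the loop equation
\begin{equation}\label{eq:loop}
\E\Big[\Phi\Big(\frac\beta2GP+\Big(1-\frac\beta2\Big)\sum_j\psi_j'\Big)+\sum_j\psi_j\,\partial_j\Phi\Big]=0.
\end{equation}
Since $\Im S<0$, we have $\sum|\psi_j'|\le|\Im S|/\eta\le|P|/\eta$. Also $|\psi|\le C/\eta$ and $|G|\le C|P|$. In the Gaussian case the last bound follows from $|P|\ge2n\Im\sqrt{z^2-1}\ge n|\sqrt{z^2-1}|$. Taking $\Phi=G^{q-1}\bar G^q/P$, for an integer $q\ge1$, gives
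\[
\E|G|^{2q}\le C_q\big(\eta^{-1}\E|G|^{2q-1}+\eta^{-2}\E|G|^{2q-2}\big).
\]
By H\"older's inequality, $\|G\|_q\le C_q/\eta$ for every $q$.

Let $f$ be supported in an interval of length $l$ inside $[-1,1]$, or in an arc of length $l$, possibly the whole circle. Extend it by $\tilde f=(f(E)+i\eta f'(E))\chi(\eta/l)$, with a standard cutoff $\chi$. Then $|\bar\partial\tilde f|\le C|\eta|\sup|f''|$, and the Helffer--Sj\"ostrand formula $\nu(f)=-\frac1\pi\int G\,\bar\partial\tilde f$ gives
\begin{equation}\label{eq:HS}
\|\nu(f)\|_q\le C_q\,l^2\sup|f''|.
\end{equation}
This proves (a) for the circular ensemble.

In the Gaussian case we also need the bound of \cite[Section 1.1]{BMP}, valid for all $\beta>0$:
\begin{equation}\label{eq:out}
\PP(\max_k|\lambda_k|>1+yn^{-2/3})\le Ce^{-cy^{3/4}},\qquad0\le y\le n^{2/3}.
\end{equation}
The number of eigenvalues within $\eta$ of $1$ is at most $2\eta|\Im S(1+i\eta)|\le2\eta|G|+Cn\eta^{3/2}$. Take $\eta=c(t/n)^{2/3}$ with $t\le n$. The probability that more than $t$ eigenvalues lie outside $(-1,1)$ is then at most $C_qt^{-q}+Ce^{-c\sqrt t}$. So their number has bounded moments.

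Now let $f$ be as in (a). The function $f_0(t)=\kappa^2/(\kappa^2+(t-1)^2)$ obeys the same bounds up to a constant. It satisfies $\nu(f_0)=-\kappa\Im G(1+i\kappa)$ and $f_0(1)-f_0(-1)\ge4/5$. Subtracting a constant and a bounded multiple of $f_0$, we may assume $f(\pm1)=0$. Then $f$ is bounded, so the eigenvalues outside $(-1,1)$ contribute $O(1)$ in $L^q$. Decompose $f1_{(-1,1)}$ by a smooth partition of unity, dyadic in the distance $l$ to the nearer edge. By (\ref{eq:HS}), a piece near $1$ contributes $O(\min(l/\kappa,\kappa/l))$ and a piece near $-1$ contributes $O(\kappa l)$. Summing proves (a).

For (b), let $b$ be a $C^1$ function with $|b'|\le l^{-2}$, supported in an interval of length $l\le L'$. Here $L'$ is the distance from that interval to $\{\frac12,n+\frac12\}$, or $L'=n$ on the circle. We claim that
\begin{equation}\label{eq:bump}
\Big\|\int b\,\Delta\Big\|_q\le C_q\log(2L'/l).
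\end{equation}
If $\int b=0$, the integral is $\nu(f)$, where $f$ is the primitive of $b$ in the original variable, and (\ref{eq:HS}) bounds it by $C_q$. In general, telescope through bumps with the same integral and doubling widths, until the width is comparable to $L'$. The last bump is controlled by (a). On the circle we also use that $\Delta$ has average $\bar u$. This proves (\ref{eq:bump}).

Since $x-\Delta(x)$ is nondecreasing, bumps of width one give $\|\Delta(x)\|_q\le C_q\log(2+L')$. Near the two ends one also uses that the counting function lies in $[0,n]$. If $\pm u_k>t$, then $\pm\Delta(k\pm t)\ge t$. This gives the bound on $u_k$, and $\|u_k\|_q\le C_q\log n$ on the circle.

The indicator of an interval of length $l$ is a sum of smooth pieces of widths $2^{-i}l$, boundedly many for each $i$. So (\ref{eq:bump}) bounds the norm of the integral of $\Delta$ over it by $C_ql\log(2L/l)$. Finally
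\[
\int_{x_k}^{x_{k+1}}\Delta=\tfrac12(u_k+u_{k+1})+\tfrac12(u_{k+1}^2-u_k^2).
\]
Summing, and using the monotonicity of $x-\Delta(x)$ to move the endpoints, we get
\begin{equation}\label{eq:area}
\sum_{k=i}^ju_k=\int_i^j\Delta+O\big(1+u_i^2+u_j^2+\Delta(i)^2+\Delta(j)^2\big).
\end{equation}
The error is $O(\log^2L)$ in $L^q$, and (b) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:clt}]
By (\ref{eq:area}) we may replace sums by integrals of $\Delta(Ks)$. By (\ref{eq:bump}), smoothing an indicator at scale $\delta$ costs $O(\delta\log(1/\delta))$ in $L^2$. By linearity it is therefore enough to treat one smooth $b$. On the circle, the result is the central limit theorem for trigonometric polynomials \cite{JM}, extended by Lemma \ref{lem:rig}(a).

In the Gaussian case the statistic is $\nu(f)$, where $f$ satisfies the hypothesis of Lemma \ref{lem:rig}(a) up to a constant, with $\kappa=(K/n)^{2/3}$. Johansson's theorem \cite{J} says that, for fixed smooth $f$ with bounded derivatives, $\nu(f)=-\int f'D_n$ is asymptotically Gaussian. Its mean $\mathsf m(f)$ and variance $\mathsf v(f)$ are obtained by giving $D_n(\cos\vartheta)$ the mean and covariance (\ref{eq:X}). For our $f$, which depends on $n$, these converge to the mean and variance of $\int bX$. It remains to see that the Gaussian approximation is uniform as $n\kappa^{3/2}\to\infty$.

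Fix $\epsilon>0$. In the proof of Lemma \ref{lem:rig}(a), discard the dyadic pieces whose bounds are small, and the part of each remaining Helffer--Sj\"ostrand integral very close to the real axis. The eigenvalues outside $(-1,1)$ contribute $o(1)$, by (\ref{eq:out}) and the normalization $f(\pm1)=0$. We obtain a function
\[
f_\epsilon(t)=\Re\int\frac{\mu(dz)}{z-t}
\]
with $\|\nu(f-f_\epsilon)\|_2\le\epsilon$ whenever $n\kappa^{3/2}$ is large. The complex measure $\mu$ has total variation at most $C_\epsilon\kappa$, and on its support $|\Re z|\le1$, $\Im z\ge\kappa/C_\epsilon$ and $|z-1|\le C_\epsilon\kappa$. Letting $n\to\infty$ with $f$ held fixed shows that $\mathsf m(f-f_\epsilon)^2+\mathsf v(f-f_\epsilon)\le\epsilon^2$.

Use (\ref{eq:loop}) with $\Phi=e^{i\tau\nu(f_\epsilon)}$ and bounded $\tau$, at such $z$ and at $\bar z$. By Lemma \ref{lem:rig}(a), the terms $G^2$, $\nu(\psi')$ and $\nu(\psi f_\epsilon')$ are $O_\epsilon(\kappa^{-2})$ in $L^1$. Thus
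\[
\E[G\Phi]=\frac{\E\Phi}{2\beta\sqrt{z^2-1}}\int\Big(\Big(1-\frac\beta2\Big)\psi'+i\tau\psi f_\epsilon'\Big)\rho+O_\epsilon\Big(\frac1{n\kappa^{5/2}}\Big).
\]
Integrating against $\mu$ gives $\partial_\tau\E\Phi=(iA-\tau V)\E\Phi+O_\epsilon(1/K)$, where $A$ and $V$ depend only on $f_\epsilon$. Letting $n\to\infty$ with $f_\epsilon$ held fixed identifies them as $\mathsf m(f_\epsilon)$ and $\mathsf v(f_\epsilon)$. Solve the differential equation and let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:circ}]
By reflection it is enough to treat the plus sign. We first show that, for continuous $h$,
\begin{equation}\label{eq:weighted}
\PP\Big(\max_{k\in nJ}\big(u_k-h(k/n)\big)\le a_n+t\Big)\to\E\exp\Big(-c_*e^{-\gamma t}\int_Je^{-\gamma h}\,dZ^Y\Big).
\end{equation}
For this step we work on $\mathbb T$, in the notation of Theorem \ref{thm:PZ}. At $\theta=\theta_j+s/n$ we have
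\[
C_n(\theta,\omega+b_n)-b_n=\lfloor s+f_j(s)\rfloor_{\omega-\theta}-s\le f_j(s).
\]
Define
\[
T(\phi,f)=\sup_s\big(\lfloor s+f(s)\rfloor_\phi-s\big),\qquad\Gamma_i(\phi,t)=p_i\{f:T(\phi,f)>t\}.
\]
Since $\lfloor y\rfloor_\phi=\phi+\lfloor y-\phi\rfloor_0$, the function $\Gamma_i$ is nonincreasing in each of the coordinates $\phi$ and $t-\phi$. It is at most $p_i\{\max f>t\}$. By (i) and (ii) this is bounded in $i$, because the limit law of $\max\varphi_n-b_n$ charges every half-line. By Helly's selection argument, a subsequence of the $\Gamma_i$ converges to a function $\Gamma$ at its continuity points, which have full Lebesgue measure. At these points the convergence persists if the argument is perturbed by $o(1)$.

If $|y-y'|\le\delta$ and $|\phi-\phi'|\le\delta$, then
\[
\lfloor y'\rfloor_{\phi'+2\delta}-3\delta\le\lfloor y\rfloor_\phi\le\lfloor y'\rfloor_{\phi'-2\delta}+3\delta.
\]
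So (ii) bounds the probability of no exceedance on $J$ from both sides by Poisson void probabilities, with errors and perturbations that vanish as $i\to\infty$. The truncation at $-i$ does not affect exceedances of a fixed level. Let $n\to\infty$ and then $i\to\infty$. By Fubini's theorem and dominated convergence, for almost every $(\omega,t)$,
\begin{multline}\label{eq:cox}
\PP\big(C_n(\cdot,\omega+b_n)-b_n\le t+h\text{ on }J\big)\\
\to\E\exp\Big(-\int_J\Gamma(\omega-\theta,t+h(\theta))\,\cD(d\theta)\Big).
\end{multline}
As $\cD$ has no atoms, this remains true if $J$ and $h$ are rotated by $o(1)$.

By stationarity, $C_n(\cdot+\frac\tau{n+1},\omega+\tau)$ has the law of $C_n(\cdot,\omega)$. So the limit in (\ref{eq:cox}) does not depend on $\omega$. If $\Gamma$ took different values at two continuity points with the same $t$, then $h=0$ and a short arc $J$ around $0$ would contradict this. Hence $\Gamma=\Gamma(t)$ almost everywhere.

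Now take $J=\mathbb T$ and $h=0$, average over $\omega$, and compare with (i). The centering there is $b_n+O(1)$, since $|C_n-\varphi_n|\le2\pi$, and we may pass to a subsequence along which the difference converges. The Laplace transform of $\cD(\mathbb T)$ is strictly decreasing, so $\Gamma(t)=ce^{-\gamma t/2\pi}$ for some $c\in(0,\infty)$. By monotonicity, (\ref{eq:cox}) averaged over $\omega$ holds for every $t$.

The local maxima of $C_n/2\pi$ are the numbers $-(u_k-\bar u)$ of the ensemble of size $n+1$. They occur at angles $2\pi k/n+o(1)$, uniformly in probability. Use (iii), restore the independent Gaussian $\bar u$, and reflect. This proves (\ref{eq:weighted}).

To obtain joint convergence with the field we change variables, as in \cite{J,Sh}. Let $h$ be a real trigonometric polynomial on $\R/\Z$. Let $\mathcal J_n$ be the density ratio, including the Jacobian, for the substitution $x_k\mapsto x_k+h(x_k/n)$. Then $\E\mathcal J_n=1$. In every $C^m$ norm,
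\begin{multline*}
\log\frac{\sin\pi\big(s-s'+\frac{h(s)-h(s')}n\big)}{\sin\pi(s-s')}\\
=\frac\pi n(h(s)-h(s'))\cot\pi(s-s')-\frac{\pi^2(h(s)-h(s'))^2}{2n^2\sin^2\pi(s-s')}+O(n^{-3}).
\end{multline*}
Integrate against $\frac\beta2(n\,ds+\nu)^{\otimes2}$. The term of order $n$ vanishes. The terms quadratic in $\nu$, the diagonal terms and the logarithm of the Jacobian tend to zero in probability, by Fourier expansion and Lemma \ref{lem:rig}(a). Including the factor $e^{-\bar u^2/2}$, we find that, in probability,
\[
\log\mathcal J_n=-\langle\Delta(n\,\cdot),h\rangle-\tfrac12\langle h,h\rangle+o(1),\qquad
\langle f,h\rangle=\hat f_0\hat h_0+2\beta\pi^2\sum_{k\ne0}|k|\hat f_k\overline{\hat h_k}.
\]
This is the Cameron--Martin inner product of $Y$. By Lemma \ref{lem:clt}, $\mathcal J_n$ converges in law to $\mathcal J=\exp(-\langle Y,h\rangle-\frac12\langle h,h\rangle)$. As $\E\mathcal J=1$, the $\mathcal J_n$ are uniformly integrable.

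Let $A_n=\{\max_{k\in nJ}u_k\le a_n+t\}$. We have $\max_k|h(x_k/n)-h(k/n)|\to0$ in probability, and the limit in (\ref{eq:weighted}) is continuous in $t$. So the substitution turns the left side of (\ref{eq:weighted}) into $\E[\mathcal J_n;A_n]+o(1)$. Since $e^{-\gamma h}Z^Y=Z^{Y-h}$, the Cameron--Martin formula turns the right side into $\E[\mathcal J\exp(-c_*e^{-\gamma t}Z^Y(J))]$.

Take any subsequential joint limit $(Y,\iota)$ of the statistics in Lemma \ref{lem:clt} and of $1_{A_n}$. The variables $\mathcal J$ span a dense subspace of $L^2(\sigma(Y))$. Hence $\E[\iota\mid Y]=\exp(-c_*e^{-\gamma t}Z^Y(J))$, which proves the proposition.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AZ} Augeri, F. and Zeitouni, O.: Maximum of the characteristic polynomial of random Jacobi matrices. (2025) Preprint, arXiv:2512.13289
\bibitem{BEY} Bourgade, P., Erd\H os, L. and Yau, H.-T.: Edge universality of beta ensembles, \emph{Comm. Math. Phys.} \textbf{332} (2014)
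\bibitem{BEYY} Bourgade, P., Erd\H os, L., Yau, H.-T. and Yin, J.: Fixed energy universality for generalized Wigner matrices, \emph{Comm. Pure Appl. Math.} \textbf{69} (2016)
\bibitem{BLZ} Bourgade, P., Lopatto, P. and Zeitouni, O.: Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices, \emph{Geom. Funct. Anal.} \textbf{35} (2025), arXiv:2312.13335
\bibitem{BMP} Bourgade, P., Mody, K. and Pain, M.: Optimal local law and central limit theorem for $\beta$-ensembles, \emph{Comm. Math. Phys.} \textbf{390} (2022), arXiv:2103.06841
\bibitem{CC} Charlier, C. and Claeys, T.: Global rigidity and exponential moments for soft and hard edge point processes, \emph{Probab. Math. Phys.} \textbf{2} (2021)
\bibitem{CMN} Chhaibi, R., Madaule, T. and Najnudel, J.: On the maximum of the C$\beta$E field, \emph{Duke Math. J.} \textbf{167} (2018)
\bibitem{CFLW} Claeys, T., Fahs, B., Lambert, G. and Webb, C.: How much can the eigenvalues of a random Hermitian matrix fluctuate?, \emph{Duke Math. J.} \textbf{170} (2021)
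\bibitem{DRSV} Duplantier, B., Rhodes, R., Sheffield, S. and Vargas, V.: Renormalization of critical Gaussian multiplicative chaos and KPZ relation, \emph{Comm. Math. Phys.} \textbf{330} (2014)
\bibitem{E} Eldan, R.: Thin shell implies spectral gap up to polylog via a stochastic localization scheme, \emph{Geom. Funct. Anal.} \textbf{23} (2013)
\bibitem{FHK} Fyodorov, Y.V., Hiary, G.A. and Keating, J.P.: Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function, \emph{Phys. Rev. Lett.} \textbf{108} (2012)
\bibitem{FS} Fyodorov, Y.V. and Simm, N.J.: On the distribution of the maximum value of the characteristic polynomial of GUE random matrices, \emph{Nonlinearity} \textbf{29} (2016)
\bibitem{H} Holley, R.: Remarks on the FKG inequalities, \emph{Comm. Math. Phys.} \textbf{36} (1974)
\bibitem{JM} Jiang, T. and Matsumoto, S.: Moments of traces of circular beta-ensembles, \emph{Ann. Probab.} \textbf{43} (2015)
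\bibitem{J} Johansson, K.: On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} \textbf{91} (1998)
\bibitem{JS} Junnila, J. and Saksman, E.: Uniqueness of critical Gaussian chaos, \emph{Electron. J. Probab.} \textbf{22} (2017)
\bibitem{KR} Karlin, S. and Rinott, Y.: Classes of orderings of measures and related correlation inequalities I, \emph{J. Multivariate Anal.} \textbf{10} (1980)
\bibitem{LNPZ} Lambert, G., Najnudel, J., Paquette, E. and Zeitouni, O.: The mass of the critical C$\beta$E chaos. (2026) Preprint, arXiv:2611.38764
\bibitem{PZ} Paquette, E. and Zeitouni, O.: The extremal landscape for the C$\beta$E ensemble, \emph{Forum Math. Sigma} \textbf{13} (2025), arXiv:2209.06743
\bibitem{P} Powell, E.: Critical Gaussian multiplicative chaos: a review, \emph{Markov Process. Related Fields} \textbf{27} (2021)
\bibitem{RRV} Ram\'irez, J., Rider, B. and Vir\'ag, B.: Beta ensembles, stochastic Airy spectrum, and a diffusion, \emph{J. Amer. Math. Soc.} \textbf{24} (2011)
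\bibitem{Sh} Shcherbina, M.: Change of variables as a method to study general $\beta$-models: bulk universality, \emph{J. Math. Phys.} \textbf{55} (2014)
\bibitem{SS} Sinai, Ya.G. and Soshnikov, A.B.: A refinement of Wigner's semicircle law in a neighborhood of the spectrum edge for random symmetric matrices, \emph{Funct. Anal. Appl.} \textbf{32} (1998)
\bibitem{W} Wong, P.: Local semicircle law at the spectral edge for Gaussian $\beta$-ensembles, \emph{Comm. Math. Phys.} \textbf{312} (2012)
\end{thebibliography}
\end{document}
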